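\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\disc}{disc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Reducibility probability for random graphs]{The probability that the characteristic polynomial of a random graph is reducible}
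\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact asymptotics of the probability that the characteristic polynomial of $G(n,p)$ is reducible over the rationals, for every fixed $p$ sufficiently close to $0$ or $1$. It is $(1+o(1))n(1-p)^{n-1}$ in the first case and $(1+o(1))\binom n2(p^2+(1-p)^2)^{n-2}$ in the second. We obtain a similar formula for directed graphs, and an exponentially small bound for undirected graphs of every fixed density. These results follow from a structure theorem. If the edges of an arbitrary graph are flipped independently with a small probability $p$, then, outside an event of probability $e^{-Kpn}$ with $K$ as large as we like, all irreducible factors but one come from eigenvectors of bounded support. The proof rests on an exponentially accurate count of eigenvalues modulo exponentially large primes, and uses the recently obtained zero-free half-plane for Dedekind zeta functions.
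\end{abstract}

\maketitle

\section{Introduction}

Suppose that the characteristic polynomial of a large random integer matrix happens to factor over the integers. What is the likely cause? A heuristic discussed by O'Rourke and Wood \cite{OW} and by Borst et al.\ \cite{BBBSWW} predicts that the cause is elementary. For the adjacency matrix of a random graph, the elementary causes are an isolated vertex and a pair of \emph{twins}, that is, two vertices with the same neighbors among the other $n-2$. Both have exponentially small probability when the edge density is fixed. To confirm the prediction one must show that all other factorizations, of all degrees, are together rarer still.

For polynomials with independent coefficients the elementary factors appear with polynomially small probability, and much is known; see Breuillard and Varj\'u \cite{BV}, Bary-Soroker, Koukoulopoulos, and Kozma \cite{BKK}, and Kogler \cite{Ko}. For matrices, O'Rourke and Wood \cite{OW} used pointwise delocalization of eigenvalues to exclude factors of low degree. In the case of $G(n,p)$ they showed that a factor of bounded degree has probability smaller than any power of $n$. Xiang \cite{Xi} excluded factors of degree up to a small power of $n$ for symmetric sign matrices with zero diagonal. Assuming the extended Riemann hypothesis, Eberhard \cite{Eb} proved irreducibility with high probability for matrices with iid entries, and Ferber, Jain, Sah, and Sawhney \cite{FJSS} proved it for symmetric sign matrices, with failure probability $\exp(-cn^{1/4})$. In arguments of this type the hypothesis can now be replaced by the zero-free half-plane of Cureton and Thorner \cite{CT}, which builds on \cite{OAI}; see also \cite{Liu}. None of these results gives even the exponential rate of the probability of reducibility.

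Sharp results are available for the single factor $x$, that is, for singularity. In the iid case we mention the work of Tikhomirov \cite{Ti}, of Hu, Song, and Wu \cite{HSW}, and of Litvak and Tikhomirov \cite{LT}, who showed that zero rows and columns dominate for Bernoulli matrices of small density. For symmetric sign matrices an exponential bound was proved by Campos, Jenssen, Michelen, and Sahasrabudhe \cite{CJMS}, and the sharp exponential rates are found in \cite{OAI2}.

In this paper we reach the same precision for all factors at once, when the density is near $0$ or $1$. For example, writing $\chi_A(x):=\det(xI-A)$, we show that the adjacency matrix $A$ of $G(n,p)$ satisfies
\[
\Prob(\chi_A\text{ is reducible})=(1+o(1))\cdot
\begin{cases}
n(1-p)^{n-1},&0<p\le p_1,\\[2pt]
\binom n2\big(p^2+(1-p)^2\big)^{n-2},&1-p_1\le p<1,
\end{cases}
\]
where $p$ is fixed and $p_1>0$ is an absolute constant (Theorem~\ref{thm:ER}). To our knowledge these are the first asymptotic formulas for the reducibility probability of a dense random matrix with bounded entries. Reducibility is always meant over $\Q$, which for monic integer polynomials is the same as over $\Z$.

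\subsection{Models of random integer matrices}

We work with random perturbations of an arbitrary matrix. The symbol $\circ$ denotes the entrywise product.

\begin{definition}[Perturbed matrix]\label{def:model}
Let $B$ be an $n\times n$ integer matrix and $\theta$ a nonzero integer, with $|B_{ij}|,|\theta|\le e^{\sqrt n}$. Let $\sigma$ be an $n\times n$ matrix of signs. A \emph{$p$-perturbed matrix} is
\[
A:=B+\theta\,\sigma\circ N,
\]
where $N$ has zero diagonal and Bernoulli$(p)$ entries elsewhere. In the \emph{symmetric model}, $B$, $\sigma$, and $N$ are symmetric and the entries of $N$ above the diagonal are independent. In the \emph{directed model}, all entries of $N$ are independent.
\end{definition}

\begin{example}[Erd\H os--R\'enyi graphs]
In the symmetric model, $N$ is the adjacency matrix of $G(n,p)$ and $J-I-N$ is that of $G(n,1-p)$, where $J$ is the all-ones matrix. Both are $p$-perturbed matrices.
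\end{example}

\begin{example}[Noisy graphs]
Take any graph, and for each pair of vertices independently, exchange edge and non-edge with probability $p$. The resulting adjacency matrix is $p$-perturbed.
\end{example}

\subsection{Main results}

An eigenvector with $j$ nonzero coordinates produces a factor of degree at most $j$, since its eigenvalue is also an eigenvalue of a $j\times j$ principal submatrix. Our main result says that such local factors are the only ones, up to an error far below the probability $(1-p)^{n-1}$ that a given row is left unperturbed.

\begin{theorem}\label{thm:main}
For every $K\ge1$ there are $s\ge1$ and $p_0>0$ such that the following holds for $0<p\le p_0$ and $n\ge n_0(K,p)$. If $A$ is a $p$-perturbed matrix, then with probability at least $1-e^{-Kpn}$:
\begin{enumerate}[(a)]
\item in the symmetric model, $\chi_A=gh$, where $g$ is irreducible of degree at least $n-s$, and all eigenvectors for the roots of $h$ are supported on one set of at most $s$ coordinates;
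\item in the directed model, either $\chi_A$ is a power of an irreducible polynomial, or one of $A$ and $A^\T$ has an eigenvector with at most $s$ nonzero coordinates.
\end{enumerate}
\end{theorem}

\begin{remark}
Our value of $p_0$ is very small. At density $1/2$ we obtain an exponential bound (Theorem~\ref{thm:alldens}), but not the sharp rate. The number-theoretic input to Theorem~\ref{thm:main} is the prime ideal theorem in the form of Theorem~\ref{thm:PIT}. That statement rests on the recent preprint \cite{CT}, and it is also a classical consequence of the extended Riemann hypothesis. Apart from it, the proof uses only standard tools.
\end{remark}

\subsection{Random matrices over finite fields}

Most of our work goes into a sharp form of pointwise delocalization modulo a prime $q$, which does not depend on Theorem~\ref{thm:PIT}. For a matrix $M$ over $\F_q$ and a set $X$ of coordinates, let $\ker_XM$ be the space of vectors in $\ker M$ supported on $X$, and put
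\[
Z_X(M):=\frac{2\,|\ker M|}{|\ker_XM|+|\ker_XM^\T|}-1\ \ge0 .
\]
When both spaces in the denominator are trivial, this is the number of nonzero vectors in $\ker M$. For a uniformly random matrix that number has mean $1-q^{-n}$.

\begin{theorem}\label{thm:local}
For every $L\ge1$ there are $s\ge1$ and $p_0>0$ such that the following holds in both models for $0<p\le p_0$ and $n\ge n_0(L,p)$. There are an event $\mathcal G$ and a random set $X\subseteq[n]$, both determined by $N$, with $\Prob(\mathcal G)\ge1-e^{-Lpn}$ and $|X|\le s$ on $\mathcal G$, such that
\[
\E\big[Z_X(A-aI)\,\1_{\mathcal G\cap\mathcal H}\big]\le\Prob(\mathcal G\cap\mathcal H)+e^{-Lpn}
\]
for every prime $q\in[e^{pn},e^{Lpn}]$, every $a\in\F_q$, and every event $\mathcal H$ determined by $X$ and the rows and columns of $A$ indexed by $X$.
\end{theorem}

\subsection{Overview and outline}

Section~\ref{sec:examples} applies Theorem~\ref{thm:main} to several models, and Section~\ref{sec:control} applies it to controllability. In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:local}. There we follow the strategy of Breuillard and Varj\'u \cite{BV}, also used in \cite{Eb,FJSS}: the number of irreducible factors is the average number of roots modulo $q$.

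For this strategy to detect an event of probability $e^{-Kpn}$, the prime $q$ must exceed $e^{Kpn}$. The mean of $|\ker N|$ is then enormous, because zero rows and large zero blocks are cheap compared with the kernel vectors they create. We therefore split the matrix into independent pieces and remove these defects from two of them. A row with a typical number of ones has entropy about $pn\log(1/p)$, and the factor $\log(1/p)$, which is also exploited in \cite{LT}, pays for the size of $q$. In Section~\ref{sec:corank} this gives a corank estimate, and hence a crude $\ell^2$ bound for the Fourier transforms of the two pieces. In Section~\ref{sec:local} a third piece upgrades the crude bound to Theorem~\ref{thm:local}. The frequencies that the third piece fails to damp are counted by using the crude bound a second time.

\subsection{Notation}

The density $p$ is always fixed, and asymptotic notation refers to $n\to\infty$, or $m\to\infty$ for blocks of size $m$. Implied constants may depend on $p$. In Sections~\ref{sec:main}--\ref{sec:local}, named constants do not depend on $p$ unless $p$ appears in their definition. We write $[n]:=\{1,\dots,n\}$. For $t\in\F_q$, let $e_q(t):=\exp(2\pi\sqrt{-1}\,t/q)$, and let $\|t\|$ be the distance from $t/q$ to $\Z$. If $\xi$ is Bernoulli$(p)$ with $p\le1/8$, then
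\[
\psi(t):=|\E\, e_q(\pm\xi t)|^2=1-2p(1-p)\big(1-\cos(2\pi t/q)\big)
\]
satisfies
\begin{equation}\label{eq:psi}
e^{-80p\|t\|^2}\le\psi(t)\le e^{-8p\|t\|^2}.
\end{equation}

\section{Example applications of the main results}\label{sec:examples}

\subsection{Erd\H os--R\'enyi random graphs}

Let
\[
T_n(p):=\binom n2\big(p^2+(1-p)^2\big)^{n-2}
\]
be the expected number of pairs of twins in $G(n,p)$.

\begin{theorem}\label{thm:ER}
There is an absolute constant $p_1>0$ such that the adjacency matrix $A$ of $G(n,p)$ has the following properties.
\begin{enumerate}[(i)]
\item If $0<p\le p_1$, then $\chi_A$ is reducible with probability $(1+o(1))n(1-p)^{n-1}$. The probability that $\chi_A$ is reducible and no vertex is isolated is $(1+o(1))T_n(p)$.
\item If $1-p_1\le p<1$, then $\chi_A$ is reducible with probability $(1+o(1))T_n(p)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $s$ and $p_0$ from Theorem~\ref{thm:main} with $K=3$. We may assume $s\ge4$. Put $p_1:=\min(p_0,1/(100s))$.

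(i) Call a set $S$ of vertices \emph{shielded} if no vertex outside $S$ has exactly one neighbor in $S$. The support of an eigenvector is shielded. For $j\le s$, the expected number of shielded sets of size $j$ is
\begin{equation}\label{eq:shield}
\binom nj\big(1-jp(1-p)^{j-1}\big)^{n-j}\le n^je^{-jp(1-sp)(n-j)},
\end{equation}
which is $O(e^{-2.9pn})$ for $j\ge3$. Shielded sets of size one are isolated vertices, and those of size two are pairs of twins. Each of these gives an integer eigenvalue, with eigenvector $e_i$ or $e_i-e_j$. By Theorem~\ref{thm:main}, reducibility therefore coincides with the presence of one of them, up to an event of probability $O(e^{-2.9pn})$. This error is $o(T_n(p))$, as $T_n(p)\ge e^{-2.1pn}$.

By the Bonferroni inequalities, there is an isolated vertex with probability $(1+o(1))n(1-p)^{n-1}$, which is much larger than $T_n(p)$. The union of two different pairs of twins is a shielded set of size three or four, so the same inequalities show that twins exist with probability $(1+o(1))T_n(p)$. Finally, if there are both twins and an isolated vertex, then there is a shielded triple or there are two isolated vertices. Both events have probability $o(T_n(p))$.

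(ii) Write $A=J-I-N$, where $N$ has density $p':=1-p$. Outside an event of probability $O(n^s(sp')^{n-s})$, every set $S$ of at most $s$ vertices has an outside vertex with no $N$-neighbor in $S$. If $S$ is the support of an eigenvector of $A$, the equation at that vertex says that the coordinates sum to zero. Hence $|S|\ge2$, and the other equations show that $S$ is shielded in $N$. We conclude as in (i), noting that a graph and its complement have the same twins.
\end{proof}

Each additional unit of degree costs roughly one more isolated vertex.

\begin{theorem}\label{thm:degree}
Let $k\ge1$ and $\varepsilon>0$, and let $p>0$ be sufficiently small in terms of $k$ and $\varepsilon$. For large $n$, the probability that $G(n,p)$ has an eigenvalue of algebraic degree between $k$ and $n/2$ is at most $e^{-(k-\varepsilon)pn}$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main} with $K=k$. Outside the exceptional event such an eigenvalue is a root of $h$, so it has an eigenvector with support of size between $k$ and $s$. Now use \eqref{eq:shield} with $ksp\le\varepsilon/2$.
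\end{proof}

The constant $k$ in the exponent is best possible whenever some graph on $k$ vertices has an irreducible characteristic polynomial, because that graph occurs as a component with probability at least a constant times $(1-p)^{kn}$. By the next theorem this is the case for all large $k$.

\subsection{Random symmetric matrices of any density}

The following result covers $G(n,p)$ for every fixed $p$, dense inhomogeneous random graphs, and symmetric sign matrices. For the last of these it replaces the bound $\exp(-cn^{1/4})$ of \cite{FJSS} by one that is optimal up to the value of $c$.

\begin{theorem}\label{thm:alldens}
Fix $\eta>0$ and distinct integers $b_0,b_1$. Let $A$ be a symmetric integer matrix with bounded entries, independent on and above the diagonal. Suppose that each off-diagonal entry lies in $\{b_0,b_1\}$ and takes each of these values with probability at least $\eta$. Then, for large $n$, $\chi_A$ is reducible with probability at most $e^{-cn}$, where $c=c(\eta)>0$.
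\end{theorem}

\begin{proof}
Take $K=1$ and $p:=\min(\eta,p_0,1/4)$. Let $p_{ij}:=\Prob(A_{ij}=b_1)$. We can generate $A$ by first sampling $B$ with $\Prob(B_{ij}=b_1)=(p_{ij}-p)/(1-2p)$ for $i<j$, and then switching each such entry to the other value with probability $p$. Given $B$, the matrix $A$ is $p$-perturbed with $\theta=b_1-b_0$, so Theorem~\ref{thm:main}(a) applies.

It remains to exclude an eigenvector with support $S$, where $|S|\le s$. Such a vector is annihilated by the submatrix $A_{S^c,S}$, whose entries are independent. One column of this submatrix then lies in the span of the others, and is thus determined by the other columns and fewer than $s$ of its own entries. The total probability is $O(n^s(1-\eta)^{n-2s})$.
\end{proof}

\subsection{Directed random graphs}

\begin{theorem}\label{thm:directed}
Let $A$ have iid Bernoulli$(p)$ entries, where $p>0$ is below a small absolute constant. Then $\chi_A$ is reducible with probability $(2+o(1))n(1-p)^{n-1}$.
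\end{theorem}

\begin{proof}
If the digraph of $A$ is not strongly connected, then $A$ is block triangular after a reordering and $\chi_A$ is reducible. This has probability $(2+o(1))n(1-p)^{n-1}$. Indeed, that is the probability that some row or column vanishes off the diagonal, and the other cuts contribute at most $\sum_{j=2}^{n-2}\binom nj(1-p)^{j(n-j)}=O(n^2(1-p)^{2n})$.

If the digraph is strongly connected, its Perron eigenvalue is simple, so $\chi_A$ is not a proper power. Also, neither $A$ nor $A^\T$ has an eigenvector with support of size one. Supports of size between $2$ and $s$ have probability $O(e^{-1.9pn})$, by the computation in \eqref{eq:shield}. Now condition on the diagonal and apply Theorem~\ref{thm:main}(b) with $K=2$.
\end{proof}

\section{Random graphs and controllability}\label{sec:control}

A graph with adjacency matrix $A$ is \emph{controllable} if the vectors $A^j\1$, $j\ge0$, span $\Q^n$, where $\1$ is the all-ones vector. This notion was one motivation for \cite{OW}. Godsil \cite{Go} conjectured that almost all graphs are controllable, and O'Rourke and Touri \cite{OT} proved it. We can identify the main cause of failure.

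\begin{theorem}
For every fixed $0<p<1$, the probability that $G(n,p)$ is not controllable is exponentially small in $n$. If $\min(p,1-p)\le p_1$, it equals $(1+o(1))T_n(p)$.
\end{theorem}

\begin{proof}
The span $W$ of the vectors $A^j\1$ is a nonzero rational invariant subspace. Hence irreducibility of $\chi_A$ implies controllability, as observed in \cite{Go}, and Theorem~\ref{thm:alldens} gives the first claim. Twins $i,j$ prevent controllability, since $e_i-e_j$ is then orthogonal to $W$. So for $p\ge1-p_1$ the second claim follows from Theorem~\ref{thm:ER}(ii) and its proof. As $W$ is invariant under $J$, a graph and its complement have the same $W$. This settles the case $p\le p_1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Cureton and Thorner \cite[Theorem~1.1]{CT} prove that no Dedekind zeta function vanishes in the half-plane $\operatorname{Re}z>31/32$. By the explicit formula \cite{LO}, any such half-plane yields the following estimate; see Frei, Sofos, and Widmer \cite[Theorem~1.1]{FSW}.

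\begin{theorem}[Prime ideal theorem, following from \cite{CT,FSW}]\label{thm:PIT}
There are absolute constants $0<\delta_0\le1/2$ and $C$ such that, for every number field $F$ of discriminant $D_F$ and every $x\ge2$, the number $\pi_F(x)$ of prime ideals of norm at most $x$ satisfies
\[
|\pi_F(x)-\operatorname{Li}(x)|\le Cx^{1-\delta_0}\big(1+\log|D_F|+[F:\Q]\log x\big)^C.
\]
\end{theorem}

Given $K$, put $L:=3K/\delta_0$ and $Q:=e^{Lpn}/2$. Let $\mathcal P$ be the set of primes in $(Q,2Q]$.

\begin{lemma}\label{lem:roots}
Let $f\in\Z[x]$ be monic and irreducible, of degree at most $n$, with all roots of modulus at most $e^n$. The number of distinct roots of $f$ in $\F_q$, averaged over $q\in\mathcal P$, is $1+O(e^{-3Kpn+o(n)})$.
\end{lemma}

\begin{proof}
Let $F:=\Q[x]/(f)$, so that $\log|D_F|\le\log|\disc f|=O(n^3)$. Apart from the $O(n^3)$ primes dividing $\disc f$, the roots of $f$ modulo $q$ correspond to the prime ideals of norm $q$. At most $n\sqrt{2Q}$ prime ideals of norm at most $2Q$ have a norm that is not prime. Apply Theorem~\ref{thm:PIT} to $F$ and to $\Q$.
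\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $s,p_0,\mathcal G,X$ from Theorem~\ref{thm:local} with the above $L$, and work on $\mathcal G$. Let $\Gamma$ be the integer matrix obtained by stacking the matrices $A_{X^c,X}A_{X,X}^i$ for $0\le i<|X|$. By the Cayley--Hamilton theorem, its kernel $W\subseteq\Q^X$ is the largest $A$-invariant subspace supported on $X$. Let $h$ be the characteristic polynomial of $A$ on the lattice $\Lambda:=W\cap\Z^X$, and write $\chi_A=gh$.

The minors of $\Gamma$ have size $e^{O(\sqrt n)}<Q$, so $\Gamma$ keeps its rank modulo every $q\in\mathcal P$. Its kernel modulo $q$ is therefore $\Lambda/q\Lambda$. This kernel contains $\ker_X(A-aI)$, and so
\begin{equation}\label{eq:localmult}
\dim\ker_X(A-aI)\le\text{the multiplicity of $a$ as a root of $h$ modulo $q$}.
\end{equation}

Let $\mu$ be the product of the distinct irreducible factors of $\chi_A$. Call $q$ \emph{good} if it does not divide $\disc\mu$. All but $O(n^3)$ primes are good. Define
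\[
\Phi:=\frac1{|\mathcal P|}\sum_{q\in\mathcal P}\frac1{q-1}\sum_{a\in\F_q}Z_X(A-aI).
\]

In the symmetric model, let $\mathcal H$ be the whole space and let $j\ge1$ be the number of irreducible factors of $g$, counted with multiplicity. Here $\mu(A)=0$, so $A$ is diagonalizable over $\overline{\F}_q$ for good $q$. If $a$ is a root of $g$ of multiplicity $r$ modulo a good prime, then \eqref{eq:localmult} gives $Z_X(A-aI)\ge q^r-1\ge r(q-1)$.

In the directed model, let $\mathcal H$ be the event that neither $A$ nor $A^\T$ has a complex eigenvector supported on $X$, and let $j$ be the number of irreducible factors of $\mu$. On $\mathcal H$ we have $h=1$, and likewise for $A^\T$. By \eqref{eq:localmult}, $Z_X(A-aI)\ge q-1$ at each root $a$ of $\mu$. Modulo a good prime, different factors of $\mu$ have no common root.

In both models Lemma~\ref{lem:roots} now gives $\Phi\ge j-e^{-2Kpn}$ on $\mathcal G\cap\mathcal H$. On the other hand, Theorem~\ref{thm:local} gives
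\[
\E[\Phi\,\1_{\mathcal G\cap\mathcal H}]\le\frac Q{Q-1}\big(\Prob(\mathcal G\cap\mathcal H)+e^{-Lpn}\big)\le\Prob(\mathcal G\cap\mathcal H)+e^{-2Kpn}.
\]
Hence $\Prob(\mathcal G\cap\mathcal H\cap\{j\ge2\})\le2e^{-2Kpn}$. Together with the bound on $\Prob(\mathcal G^c)$, this proves (b). It also proves (a): if $g$ is irreducible, then $\deg g\ge n-s>\deg h$, so $g$ is coprime to $h$ and the eigenvectors for the roots of $h$ lie in the real span of $W$.
\end{proof}

\section{A corank estimate}\label{sec:corank}

In this section $H$ and $H'$ are independent $m\times m$ matrices with iid Bernoulli$(p)$ entries, and $d:=pm$. Ranks are taken over $\F_q$.

\begin{proposition}\label{prop:corank}
For every $L\ge1$ there are $C_0(L)$ and $p_0>0$ such that the following holds for $0<p\le p_0$ and large $m$. There is a set $\mathcal T_L$ of zero-one matrices with $\Prob(H\notin\mathcal T_L)\le e^{-Ld}$ such that
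\[
\E\big[\1_{H\in\mathcal T_L}\,q^{2\corank(\sigma\circ(H-H'))}\big]\le e^{C_0(L)d}
\]
for every sign matrix $\sigma$ and every prime $q\in[e^d,e^{Ld}]$.
\end{proposition}

It is essential that $C_0(L)$ does not depend on $p$. The proof uses the row replacement method of Kahn, Koml\'os, and Szemer\'edi \cite{KKS}, in the form developed for large corank over $\Q$ by Hunter, Kwan, Sauermann, and Sawhney \cite{HKSS}. Lemma~\ref{lem:compare} is modeled on their relative anticoncentration inequality, with Lemma~\ref{lem:entropy} in place of the Brunn--Minkowski inequality. The new difficulty is that zero rows, zero columns, and zero blocks are far more likely than the bound we need.

Set
\[
R:=100L,\qquad\gamma:=\frac{e^{-120R}}{80e},\qquad C_1:=\frac{2R}\gamma,\qquad\delta:=\frac\gamma{10^5C_1}.
\]
We take $k_0$ large in terms of these constants, then $p$ small, and then $m$ large. Put $D:=\sigma\circ(H-H')$. Its entries are iid and take each of the values $\pm1$ with probability $p(1-p)$.

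Split $[m]$ into sets $J_1,J_2,J_3$, each of size at least $m/4$. A vector is \emph{typical} if it has at least $d/10$ nonzero entries in each $J_\nu$. It is \emph{heavy} if it has at least $d/20$ in each, and \emph{light} otherwise. By Chernoff's inequality, a given row or column of $H$ or of $D$ fails to be typical with probability at most $e^{-d/25}$.

We begin with a variant of Odlyzko's lemma \cite{Od}. Recall that a subspace $V\subseteq\F_q^m$ has a set of $\dim V$ \emph{pivot} coordinates, whose values determine a vector within any given coset of $V$.

\begin{lemma}\label{lem:odlyzko}
Let $y\in\{0,\pm1\}^m$ have independent coordinates, each taking each nonzero value with probability at most $p$. If $\dim V\le\gamma m$ and $b\in\F_q^m$, then
\[
\Prob\big(y\in V+b\text{ and $y$ has at least $d/20$ nonzero entries}\big)\le e^{-2Rd}.
\]
\end{lemma}

\begin{proof}
The probability of at least $d/40$ nonzero pivot entries is at most $(80e\gamma)^{d/40}=e^{-3Rd}$. Otherwise, given the pivot entries, the other entries must follow one prescribed pattern with at least $d/40$ nonzero values. This has probability at most $p^{d/40}\le e^{-3Rd}$.
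\end{proof}

In the next lemma $\Ent$ is Shannon entropy in bits, and $u_P$ is the restriction of $u$ to $P$.

\begin{lemma}\label{lem:entropy}
Let $q$ be an odd prime and let $u,u'$ be iid random vectors in $\F_q^m$. If $P\subseteq[m]$ satisfies $\E\sum_{j\in P}\|u_j\|^2\le10^{-4}|P|$, then
\[
\Ent(u+2u')\ge\Ent(u)+\frac{\Ent(u_P)}{\lceil\log_2q\rceil}-0.26|P|.
\]
\end{lemma}

\begin{proof}
Lift the coordinates in $P$ to integers in $(-q/2,q/2)$. This gives $v,v'\in\Z^P\times\F_q^{P^c}$, and we put $S:=v+2v'$. Let $\pi_iv:=v_P\bmod2^i$. Since $\pi_iv$ determines $u_P$ for $i=\lceil\log_2q\rceil$, there is an $i\ge0$ with $\Ent(\pi_{i+1}v\mid\pi_iv)\ge\Ent(u_P)/\lceil\log_2q\rceil$. Given $\pi_iv'$, the vector $S$ determines $\pi_{i+1}v$. Given $v$, it determines $v'$. Therefore
\begin{align*}
\Ent(S)&\ge\Ent(\pi_iS)+\Ent(S\mid\pi_iv,\pi_iv')\\
&\ge\Ent(\pi_iv)+\Ent(\pi_{i+1}v\mid\pi_iv)+\Ent(S\mid v,\pi_iv')\\
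&=\Ent(u)+\Ent(\pi_{i+1}v\mid\pi_iv).
\end{align*}
Now $S$ is determined by $u+2u'$ together with the integers $c_j\in\{0,\pm1\}$ nearest to $S_j/q$, for $j\in P$. If $c_j\ne0$, then $\|u_j\|$ or $\|u_j'\|$ is at least $1/6$. So $\beta_j:=\Prob(c_j\ne0)\le72\,\E\|u_j\|^2$. Since $\Ent(c_j)\le3\sqrt{\beta_j}$, the Cauchy--Schwarz inequality gives $\sum_{j\in P}\Ent(c_j)\le0.26|P|$.
\end{proof}

For $k_0\le k<\delta m$, put
\[
k':=\lceil k/2\rceil,\qquad\lambda:=C_1(pk+1),\qquad t:=\Big\lceil\frac{10^4\lambda}{pk'}\Big\rceil.
\]
By the choice of $\delta$,
\begin{equation}\label{eq:params}
1\le\lambda\le d/20000,\qquad tk'\le\gamma m,\qquad t=O(1).
\end{equation}
Call a $k$-dimensional subspace $U\subseteq\F_q^m$ \emph{spread} if there are $t$ disjoint sets $P$ of size $k'$ for which the projection $U\to\F_q^P$ is onto. Let $\rho(U)$ be the probability that a given row of $D$ is heavy and lies in $U^\perp$.

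A row of $D$ conditioned to be heavy is a sum $y_1+y_2+y_3$ of independent vectors, with $y_\nu$ supported on $J_\nu$. Let $Y:=y_\nu-y_\nu'$, where $\nu$ is uniform in $\{1,2,3\}$ and $y_\nu'$ is an independent copy of $y_\nu$. Put $\rho'(U):=\Prob(Y\in U^\perp)$.

\begin{lemma}\label{lem:compare}
If $U$ is spread and $\rho(U)\ge e^{-Rd}$, then $\rho'(U)\ge e^\lambda\rho(U)$.
\end{lemma}

\begin{proof}
Let $G(u):=\prod_\nu|\E\, e_q(y_\nu\cdot u)|$ and $\En(u):=\sum_j\|u_j\|^2$. Fourier inversion and the inequality of arithmetic and geometric means give
\begin{equation}\label{eq:rho}
\rho(U)\le q^{-k}\sum_{u\in U}G(u),\qquad\rho'(U)\ge q^{-k}\sum_{u\in U}G(u)^{2/3}.
\end{equation}
Conditioning on heaviness changes a Fourier coefficient by at most $2e^{-d/25}$. So by \eqref{eq:psi},
\begin{equation}\label{eq:G}
e^{-80p\En(u)}-2e^{-d/25}\le G(u)\le e^{-8p\En(u)}+2e^{-d/25}.
\end{equation}

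Let $\Omega:=\{u\in U:G(u)\ge e^{-3(\lambda+1)}\}$. By \eqref{eq:rho}, $\rho(U)\le q^{-k}|\Omega|+e^{-\lambda-1}\rho'(U)$. We are therefore done unless
\begin{equation}\label{eq:Omega}
|\Omega|\ge q^k\rho(U)/2\ge q^{k-R-1},
\end{equation}
where the second inequality uses $q\ge e^d$. Assume \eqref{eq:Omega}.

By \eqref{eq:params} and \eqref{eq:G}, $\En\le\lambda/p$ on $\Omega$. Let $u$ be uniform on $\Omega$. One of the $t$ disjoint sets $P$ satisfies $\E\sum_{j\in P}\|u_j\|^2\le\lambda/(pt)\le10^{-4}k'$. The fibers of $U\to\F_q^P$ have size $q^{k-k'}$, so
\[
\Ent(u_P)\ge(k'-R-1)\log_2q\ge0.76\,k'\lceil\log_2q\rceil.
\]
By Lemma~\ref{lem:entropy}, the set $\Omega':=\{u+2u':u,u'\in\Omega\}\subseteq U$ has at least $2^{k/4}|\Omega|$ elements. Since $\sqrt\En$ is subadditive, $\En\le9\lambda/p$ on $\Omega'$. Hence $G\ge e^{-721\lambda}$ on $\Omega'$, by \eqref{eq:params} and \eqref{eq:G}. It follows that
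\[
\rho'(U)\ge2^{k/4-1}e^{-500\lambda}\rho(U).
\]
Finally, $2^{k/4-1}\ge e^{501C_1(pk+1)}$, because $k\ge k_0$ and $p$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:corank}]
Let $\mathcal T_L$ consist of the matrices with the following two properties:
\begin{enumerate}[(T1)]
\item fewer than $\lceil50L\rceil$ rows, and fewer than $\lceil50L\rceil$ columns, are not typical;
\item for every $k\ge\delta m$, every $k\times k$ submatrix has at least $pk^2/2$ ones.
\end{enumerate}
These fail with probability at most $e^{-2Ld+o(m)}$ and $4^me^{-p\delta^2m^2/8}$, respectively. It suffices to prove that
\begin{equation}\label{eq:tail}
\Prob(H\in\mathcal T_L,\ \corank D=k)\le e^{-3Ldk}\qquad(k\ge k_0),
\end{equation}
for then we may take $C_0(L):=2k_0L+1$.

Suppose first that $k\ge\delta m$. Some set $I$ of $k$ rows of $D$ lies in the span of the other rows. Fix $I$, and condition on $H'$ and the rows of $H$ outside $I$. Choose a set $P$ of $m-k$ coordinates containing pivots for that span, and condition also on $H_{I,P}$. Then only one value of $H_{I,P^c}$ is possible, and by (T2) it must have at least $pk^2/2$ ones. The probability in \eqref{eq:tail} is thus at most $2^mp^{\delta dk/2}$, which is enough when $p$ is small.

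Now let $k_0\le k<\delta m$, and write $U:=\ker D$. We cover the event in \eqref{eq:tail} by four cases.

\emph{Many light rows or columns.} If a row of $H$ is typical, the corresponding row of $D$ is light with probability at most $3\cdot2^{\lceil d/10\rceil}p^{d/20}\le e^{-Rd}$, since $H'$ must cancel many of its ones. The same holds for columns. By (T1), the probability that $H\in\mathcal T_L$ and $D$ has more than $k/4$ light rows or more than $k/4$ light columns is at most $2(me^{-Rd})^{k/8}$. From now on we work on the event $\mathcal A$ that $D$ has at most $k/4$ light rows and at most $k/4$ light columns, and we use only the law of $D$.

\emph{$U$ is not spread.} Take a maximal family of disjoint sets of size $k'$ onto which $U$ projects surjectively. Its union $S$ has size less than $tk'$, and the projection of $U$ to the coordinates outside $S$ has rank less than $k'$. So the vectors of $U$ supported on $S$ form a space of dimension at least $k/2$. After a basis is chosen among the columns in $S$, at least $k/2$ columns remain, and at least $k/4$ of these are heavy. By Lemma~\ref{lem:odlyzko} and \eqref{eq:params}, this has probability at most $(m+1)^{tk'}(me^{-2Rd})^{k/4}$.

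\emph{$\rho(U)<e^{-Rd}$.} Some $m-k$ rows span $U^\perp$, and thus determine $U$. Of the other $k$ rows, at least $3k/4$ are heavy, and all lie in $U^\perp$. This has probability at most $(2m)^ke^{-3Rdk/4}$.

\emph{$U$ is spread and $\rho(U)\ge e^{-Rd}$.} Fix such a subspace $U$. Let $Y_1,\dots,Y_r$ be independent copies of $Y$, independent of $D$, where $r:=\lfloor\gamma m\rfloor$. By Lemma~\ref{lem:odlyzko}, $Y$ lies in a given subspace of dimension at most $r$ with probability at most $2e^{-2Rd}\le\rho'(U)/2$. Hence, with probability at least $(\rho'(U)/2)^r$, the $Y_i$ are linearly independent vectors of $U^\perp$.

If in addition $\ker D=U$ and $\mathcal A$ holds, we can complete the $Y_i$ to a basis of $U^\perp$ using $m-k-r$ rows of $D$. At least $r$ of the unused rows are heavy. Let $\mathcal B_{I,U}$ be the event that the $Y_i$ and the rows outside $I$ span $U^\perp$. Then
\[
\Prob(\ker D=U,\ \mathcal A)\,\big(\rho'(U)/2\big)^r\le\sum_{|I|=r}\Prob(\mathcal B_{I,U})\,\rho(U)^r.
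\]
For each $I$ the events $\mathcal B_{I,U}$ are disjoint. Summing over $U$ and using Lemma~\ref{lem:compare}, we bound the probability of this case by
\[
2^m(2e^{-\lambda})^r\le4^me^{-R(pk+1)m}\le e^{-Rdk}.
\]

As $R=100L$ and $t=O(1)$, the four bounds sum to at most $e^{-3Ldk}$ for large $m$.
\end{proof}

\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

We expand the size of the kernel in characters, as in the moment method of Wood \cite{Wo}. The use of off-diagonal blocks to recover independence in a symmetric matrix also appears in \cite{CJMS}.

Let $V$ be the disjoint union of eight \emph{parts} $V_\alpha$ of size $m$, indexed by $\alpha\in\F_2^3$, and again put $d:=pm$. A pair of distinct indices $i\in V_\alpha$, $j\in V_\beta$ has \emph{type} $\alpha+\beta$. We reserve the types $100$, $010$, and $001$ for special use. The other five types, including $000$ and $111$, are called \emph{visible}. They generate $\F_2^3$.

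We record two vectors $z,w\in\F_q^V$ as $x=(x_i)_{i\in V}$, where $x_i:=(z_i,w_i)\in\F_q^2$. Equip $\F_q^2$ with the nondegenerate symmetric form $\langle x_i,x_j\rangle:=z_iw_j+z_jw_i$. Its isotropic vectors are those on the two coordinate axes. The \emph{energy} of $x$ is
\[
\En(x):=\sum_{\{i,j\}\text{ of visible type}}\|\langle x_i,x_j\rangle\|^2.
\]

For a type $c\ne000$, let $N_c$ be the $V\times V$ matrix obtained from $N$ by keeping only the entries of type $c$. It is built from four independent $m\times m$ blocks and their transposes in the symmetric model, and from eight independent blocks in the directed model. Let $\mathcal G_{c,L}$ be the event that all these independent blocks lie in $\mathcal T_L$, and define
\[
F_{c,L}(x):=\E\big[\1_{\mathcal G_{c,L}}\,e_q\big(w^\T(\sigma\circ N_c)z\big)\big].
\]

\begin{lemma}\label{lem:L2}
Under the hypotheses of Proposition~\ref{prop:corank},
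\[
\sum_x|F_{c,L}(x)|^2\le q^{8m}e^{8C_0(L)d}.
\]
\end{lemma}

\begin{proof}
Expand the square using an independent copy $N_c'$, and sum over $w$. The result is at most $q^{8m}\,\E[\1_{\mathcal G_{c,L}}|\ker(\sigma\circ(N_c-N_c'))|]$. Each independent block contributes at most twice its corank to the dimension of this kernel. Apply Proposition~\ref{prop:corank} to each block.
\end{proof}

The next lemma counts the points of small energy. The use of sumsets to enlarge level sets goes back to Hal\'asz \cite{Ha}.

\begin{lemma}[Counting bound]\label{lem:count}
For all $L,T\ge1$ there are $s_1$ and $p_0>0$ such that the following holds for $0<p\le p_0$, large $m$, and primes $q\in[e^d,e^{Ld}]$. There are at most $2^{-m/2}q^{8m}$ points $x$ such that $\En(x)\le Tm$ and both $z$ and $w$ have more than $s_1$ nonzero coordinates.
\end{lemma}

\begin{proof}
Put $r:=\lceil\sqrt{201T}\rceil$, $s':=14(65r)^2$, and $s_1:=16s'$. For $y\in\F_q^2$ let
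\[
|y|_\alpha:=\Big(\sum_{i\in V_\alpha}\|\langle x_i,y\rangle\|^2\Big)^{1/2}.
\]
This function of $y$ is even and subadditive. Call $\alpha$ \emph{active} if there is $y_0$ with $|y_0|_\alpha\le r$ such that $\langle x_i,y_0\rangle\ne0$ for at least $s'$ indices $i\in V_\alpha$. This property depends only on the restriction of $x$ to $V_\alpha$.

\emph{Step 1: a crude count.} Let $\En_*(x)\le\En(x)$ be the energy of the pairs of type $111$. Put $T':=2T+(65r)^2$ and $L':=\max(L,100T')$. If $\En_*(x)\le T'm$, then in the symmetric model \eqref{eq:psi} gives
\[
|F_{111,L'}(x)|\ge e^{-40T'd}-4e^{-L'd}\ge\tfrac12e^{-40T'd}.
\]
By Lemma~\ref{lem:L2}, there is a constant $C'=C'(L,T)$ with
\begin{equation}\label{eq:crude}
\#\{x:\En_*(x)\le T'm\}\le e^{C'd}q^{8m}.
\end{equation}

\emph{Step 2: some $\alpha$ is active.} Let $\Omega_b:=\{y:|y|_\alpha\le b\}$. We claim that $|\Omega_{65r}|\ge16|\Omega_r|$. Consider a coset of the line $\F_qy_0$ that meets $\Omega_r$ in a nonempty set $S$. The set $S':=(S-S)\cup\{y_0\}$ lies in $\F_qy_0\cap\Omega_{2r}$ and satisfies $|S'|-1\ge|S|/2$. By the Cauchy--Davenport theorem, the sum of $S$ and $32$ copies of $S'$ has at least $\min(q,16|S|)$ elements, all in $\Omega_{65r}$. This sum is not the whole coset, because the mean of $|y|_\alpha^2$ over the coset is at least $s'/13>(65r)^2$. Summing over cosets proves the claim.

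Let $\beta:=\alpha+111$. Fix $x$ outside $V_\beta$ so that $\alpha$ is active and the other three blocks of type $111$ have total energy at most $Tm$. Let $\nu(b)$ be the number of tuples $(x_j)_{j\in V_\beta}$ with $\sum_j|x_j|_\alpha^2\le bm$. A tuple counted by $\nu(T)$ has $x_j\in\Omega_r$ for all $j$ in some set $I$ of size at least $m/2$. Let $n_I$ be the number of choices of $(x_j)_{j\in V_\beta\setminus I}$ with $\sum|x_j|_\alpha^2\le Tm$. Then
\[
\nu(T)\le\sum_I|\Omega_r|^{|I|}n_I\le4^{-m}\sum_I|\Omega_{65r}|^{|I|}n_I\le2^{-m}\,\nu\big(T+(65r)^2\big).
\]
Sum over the fixed coordinates and over $\alpha$, and use \eqref{eq:crude}. The number of points in this case is at most $8\cdot2^{-m}e^{C'pm}q^{8m}$, which is less than half of the required bound when $p$ is small.

\emph{Step 3: no $\alpha$ is active.} Call $j$ \emph{quiet} if the visible pairs containing $j$ contribute at most $200T$ to the energy. All but at most $m/100$ indices are quiet. If $j\in V_\beta$ is quiet and $\alpha+\beta$ is visible, then $|x_j|_\alpha^2\le200T+1/4\le r^2$. Since $\alpha$ is not active, $\langle x_i,x_j\rangle=0$ for all but $s'$ indices $i\in V_\alpha$. Let $\ell_\beta$ be the span of the $x_j$ with $j\in V_\beta$ quiet. It is spanned by at most two of them, so
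\begin{equation}\label{eq:perp}
x_i\in\ell_\beta^\perp\text{ for all but $2s'$ indices $i\in V_\alpha$, if $\alpha+\beta$ is visible.}
\end{equation}
Taking $\beta=\alpha$, we see that all but $m/50$ of the $x_i$ with $i\in V_\alpha$ lie in $\ell_\alpha\cap\ell_\alpha^\perp$. This space is zero or a coordinate axis. So each part has at most $3\cdot2^mq^{m+m/25}$ possible restrictions of $x$.

Call a part \emph{null} if all but $m/50$ of its $x_i$ vanish. The points in this step having a null part number at most
\[
8(3\cdot2^m)^8q^{7m+8m/25}\le q^{7.5m},
\]
which is negligible. If no part is null, then each $\ell_\alpha=\ell_\alpha^\perp$ is a coordinate axis, and \eqref{eq:perp} forces $\ell_\alpha=\ell_\beta$ whenever $\alpha+\beta$ is visible. Thus all eight axes coincide, and all but $16s'$ of the $x_i$ lie on this axis. Then $z$ or $w$ has at most $s_1$ nonzero coordinates, so $x$ is not counted.
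\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Put $s:=16\lceil140L\rceil$, $L_1:=8s+7$, and $T:=4C_0(L_1)+2L_1^2$. Take $s_1$ from Lemma~\ref{lem:count} with parameters $L_1$ and $T$. Let $\mathcal S$ be the set of vectors in $\F_q^n$ with at most $s_2:=s_1+L_1$ nonzero coordinates. We take $p$ small in terms of all these constants.

\emph{The set $X$ and the event $\mathcal G$.} Split $[n]$ into eight nearly equal sets indexed by $\F_2^3$, and reveal the entries of $N$ of type $100$. Let $X$ be the set of indices whose row or column contains fewer than $pn/16$ revealed ones. A given row or column is deficient in this sense with probability at most $e^{-pn/70}$. If $|X|>s$, then one of the eight sets contains $s/16$ deficient rows or $s/16$ deficient columns, and these involve disjoint sets of entries. Thus $\Prob(|X|>s)\le e^{-2Lpn+o(n)}$.

Suppose $|X|\le s$. By a fixed rule, choose in each of the eight sets a subset $V_\alpha$ of size $m:=\lfloor n/8\rfloor-s$ that avoids $X$. Then $n-8m\le L_1$. Also $L_1d\ge2Lpn$, so $q\in[e^d,e^{L_1d}]$. Reveal all entries with an index outside $V=\bigcup_\alpha V_\alpha$, and let $\mathcal F$ denote everything revealed so far. Given $\mathcal F$, the remaining entries have their original distribution. They form three independent pieces: $N_{010}$, $N_{001}$, and the entries of visible type. Define
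\[
\mathcal G:=\{|X|\le s\}\cap\mathcal G_{010,L_1}\cap\mathcal G_{001,L_1}.
\]
By Proposition~\ref{prop:corank}, $\Prob(\mathcal G^c)\le e^{-Lpn}$.

\emph{The Fourier expansion.} Let $M:=\theta^{-1}(A-aI)$ over $\F_q$, which is a fixed matrix plus $\sigma\circ N$. We have $|\ker M|=q^{-n}\sum_{z,w}e_q(w^\T Mz)$. The terms with $z\in\mathcal S$, and those with $w\in\mathcal S$, can be summed exactly. Inclusion and exclusion gives
\[
|\ker M|\le|\mathcal S\cap\ker M|+|\mathcal S\cap\ker M^\T|+q^{-n}|\mathcal S|^2+q^{-n}\sum_{z,w\notin\mathcal S}e_q(w^\T Mz).
\]
Multiply by $\1_{\mathcal G}$ and take the expectation given $\mathcal F$. For fixed $z,w$, with restriction $x$ to $V$, the expectation factors over the three pieces. By \eqref{eq:psi}, the visible piece has modulus at most $e^{-2p\En(x)}$. In the directed model this uses $\|\langle x_i,x_j\rangle\|^2\le2\|w_iz_j\|^2+2\|w_jz_i\|^2$. Summing over the coordinates outside $V$, we bound the contribution of the last term by
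\[
q^{L_1-8m}\sum_x|F_{010,L_1}(x)|\,|F_{001,L_1}(x)|\,e^{-2p\En(x)},
\]
where $x$ ranges over the points for which $z$ and $w$ both have more than $s_1$ nonzero coordinates in $V$.

By the Cauchy--Schwarz inequality and Lemma~\ref{lem:L2}, the points with $\En(x)>Tm$ contribute at most
\[
q^{L_1}e^{8C_0(L_1)d}e^{-2Td}\le e^{-3L_1d}.
\]
By Lemma~\ref{lem:count}, the other points contribute at most $q^{L_1}2^{-m/2}\le e^{-3L_1d}$. As $|\mathcal S|\le(nq)^{s_2}$, the term $q^{-n}|\mathcal S|^2$ is smaller still.

Let $\kappa:=|\ker_XM|+|\ker_XM^\T|\ge2$, which is determined by $\mathcal F$. Let $\Delta$ be the number of vectors in $\mathcal S\cap\ker M$ not supported on $X$, plus the corresponding number for $M^\T$. We have shown that
\[
\E\big[\1_{\mathcal G}|\ker M|\bigm|\mathcal F\big]\le\kappa\,\Prob(\mathcal G\mid\mathcal F)+\E[\Delta\mid\mathcal F]+e^{-2Lpn}.
\]
Multiply by $2/\kappa$, subtract $\Prob(\mathcal G\mid\mathcal F)$, and integrate over $\mathcal H\cap\{|X|\le s\}$, which is determined by $\mathcal F$. This gives
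\[
\E\big[Z_X(M)\,\1_{\mathcal G\cap\mathcal H}\big]\le\Prob(\mathcal G\cap\mathcal H)+\E\Delta+e^{-2Lpn}.
\]

\emph{Sparse vectors not supported on $X$.} It remains to bound $\E\Delta$, which we do without conditioning on $\mathcal F$. Fix $z\in\mathcal S$ with support $S$, and fix $i\in S$. Condition on all the independent entries except $N_{ji}$, $j\notin S$. The equations $(Mz)_j=0$ for $j\notin S$ leave at most one possibility for these entries. If $i\notin X$, that possibility must contain at least $pn/16-s_2$ ones. The same argument applies to $M^\T$, and so
\[
\E\Delta\le2s_2(nq)^{s_2}\,p^{pn/16-s_2}\le e^{-2Lpn},
\]
because $q\le e^{Lpn}$ and $\log(1/p)$ is large in terms of $s_2$ and $L$. This completes the proof.
\end{proof}

\end{document}
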